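\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title[Combinatorial rigidity of endomorphisms]{Combinatorial rigidity of post-critically finite endomorphisms of $\PP^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
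We extend Thurston's rigidity theorem to all dimensions. Combinatorially equivalent post-critically finite endomorphisms of $\PP^k$ are conjugate by a projective transformation, unless one of finitely many one-dimensional return maps attached to them is a flexible Latt\`es map.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

W.~Thurston proved that a post-critically finite rational function is determined, up to M\"obius conjugacy, by its combinatorial class as a branched covering, with the flexible Latt\`es maps as the only exceptions (see~\cite{DH}). This theorem is the reason why Hubbard trees and similar models can be used to classify rational functions.

Post-critically finite endomorphisms in higher dimension go back to J.~E.~Forn{\ae}ss and N.~Sibony~\cite{FS}. V.~Nekrashevych~\cite{Nek} constructed an analogue of the Hubbard tree for one of their examples, and many more examples were found by S.~Koch~\cite{Koch}. Much is now known about the dynamics of such maps, see~\cite{Ueda,Jon,Rong,Ast,DLTW,SZ1,SZ2}. To our knowledge, however, it has remained open in every dimension $k\ge2$ whether the combinatorics determines the map.

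The closest earlier results concern parameter spaces. P.~Ingram~\cite{Ing} showed that there are no algebraic families of post-critically finite maps among those that act as the power map on a totally invariant hyperplane. T.~Gauthier, J.~Taflin and G.~Vigny~\cite{GTV} proved that post-critically finite maps are not Zariski dense. A theorem about families does not give uniqueness, since two equivalent maps are not known in advance to lie in one connected family.

In this paper we prove a uniqueness theorem in all dimensions. We attach to a post-critically finite endomorphism of $\PP^k$ finitely many self-maps of compact Riemann surfaces. In the absence of continuous symmetries, they are the return maps on certain periodic curves. If none of them is a flexible Latt\`es map, then the endomorphism is determined by its combinatorial class. In general, the marked moduli of these Latt\`es maps are the only further invariants (Theorem~\ref{th:main}). Nothing is assumed about the singularities of the post-critical set or about expansion. In dimension two we get more (Theorem~\ref{th:plane}): for instance, among maps with non-empty Fatou set the exceptions are exactly the suspensions of flexible Latt\`es maps.

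Thurston's argument does not apply directly, since lifting by a holomorphic map in several variables does not preserve dilatation. We use it only on curves. The preimages of the post-critical set cut out a Zariski dense connected web of preperiodic curves, and the equivalence can be made conformal on each of them. This forces the equations of the preimages of the two post-critical sets to satisfy the same algebraic relations, from which we recover the conjugacy.

The maps to algebraic tori given by these equations, and the stabilizers of their images, were used earlier by R.~Sun and S.~Zhao~\cite{SZ1} to study hyperbolicity. Recovering a function field from multiplicative data is an idea from anabelian geometry, see~\cite{BT}.

One point is left open. We do not claim that every map with a flexible Latt\`es return map fails to be rigid. In dimension two, we do not know whether the maps in the second case of Theorem~\ref{th:plane} must be Latt\`es maps of $\PP^2$.

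\subsection{Overview of the paper}

Section~\ref{s:maps} contains the definitions and the two main theorems. Section~\ref{s:techniques} lists, without proofs, the known results that we use.

Section~\ref{s:special} deals with a single endomorphism. We describe its continuous symmetries and construct the web of curves. In Section~\ref{s:curves} we replace an equivalence by Teichm\"uller maps on these curves. The conjugacy is constructed in Section~\ref{s:conjugacy}.

Section~\ref{s:plane} treats dimension two. The last section gives simple criteria for rigidity, and shows that the iterated monodromy group alone does not determine the map.

\section{The endomorphisms}\label{s:maps}

Let $X=\PP^k$, and let $f$ be a holomorphic endomorphism of $X$ of algebraic degree $d\ge2$. It is \emph{post-critically finite} if $D=\bigcup_{n\ge1}f^n(\Crit f)$ is algebraic, which we assume throughout. Put
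\[D_n=f^{-n}(D),\qquad U_n=X\setminus D_n,\qquad U=U_0.\]
The hypersurfaces $D_n$ increase, $\Crit f^n\subset D_n$, and $f:U_{n+1}\to U_n$ is a covering of degree $d^k$. We fix a homogeneous lift $F$ of $f$ to $\C^{k+1}$. Objects attached to a second post-critically finite endomorphism $g$ are marked by primes.

\begin{defi}\label{def:equiv}
The maps $f$ and $g$ are \emph{combinatorially equivalent} if there is an isotopy of homeomorphisms $h_t:X\to X$, $0\le t\le1$, acting trivially on $H^2(X,\Z)$, such that
\[h_t(D)=D'\ \text{ for all }t,\qquad h_0\circ f=g\circ h_1.\]
The map $f$ is \emph{rigid} if every $g$ equivalent to it is conjugate to it by a projective transformation.
\end{defi}

For $k=1$ this is Thurston's definition. A topological conjugacy acts on $H^2(X,\Z)$ by $\pm1$. So a map that is topologically conjugate to a rigid map $f$ is projectively conjugate to $f$ or to its complex conjugate.

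We need three objects attached to $f$.
\begin{itemize}
\item The \emph{exceptional set} $E$ consists of the points $x$ with $f^{-n}(x)\subset D$ for all $n\ge0$.
\item The group $G$ is the identity component of the group of projective transformations preserving $D$. We put $m=\dim G$. We will see that $G$ is an algebraic torus and that $f$ maps orbits onto orbits.
\item The \emph{strata} are the classes of points that can be moved to one another by isotopies of the pair $(X,D)$. We will see that there are finitely many strata and that they are $G$-invariant algebraic varieties.
\end{itemize}

A \emph{flexible Latt\`es map} is a self-map of $\C/\Lambda$ or of $(\C/\Lambda)/{\pm1}$, for a lattice $\Lambda$, induced by $z\mapsto az+b$ with $a\in\Z$ and $|a|\ge2$.

\begin{defi}
A \emph{periodic special curve} is a periodic subvariety $Z\not\subset E$ of dimension $m+1$ that is the closure of a stratum. Let $p$ be its period, and let $C_Z$ be the compact Riemann surface with function field $\C(Z)^G$. The self-map of $C_Z$ induced by $f^p$ is the \emph{return map} of $Z$. We call $Z$ \emph{flexible} if its return map is a flexible Latt\`es map.
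\end{defi}

If $m=0$, then $Z$ is an ordinary curve and $C_Z$ is its normalization.

\begin{theorem}\label{th:main}
A post-critically finite endomorphism of $\PP^k$ with no flexible periodic special curve is rigid.

More generally, a combinatorial equivalence between $f$ and $g$ induces, for each of the finitely many periodic special curves $Z$ of $f$, a quasiconformal conjugacy $\tau_Z:C_Z\to C_{Z'}$ of return maps. It is conformal if $Z$ is not flexible. If all the maps $\tau_Z$ are conformal, then $f$ and $g$ are conjugate by a projective transformation.
\end{theorem}

\begin{theorem}\label{th:plane}
A post-critically finite endomorphism $f$ of $\PP^2$ is rigid unless one of the following holds.
\begin{enumerate}
\item In suitable coordinates $f=[P(x,y):Q(x,y):z^d]$, where $[P:Q]$ is a flexible Latt\`es map.
\item The set $E$ is empty, and the first return map on the normalization of every periodic component of $D$ is a flexible Latt\`es map.
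\end{enumerate}
\end{theorem}

Both cases contain maps that are not rigid, see Section~\ref{s:plane}.

\section{Techniques}\label{s:techniques}

\subsection{Topology of algebraic sets}\label{ss:top}
The irreducible components of a complex analytic set are the closures of the connected components of the locus where it is a topological manifold. Hence homeomorphisms of analytic sets respect irreducible components and lift to normalizations. An isotopy that starts at the identity and preserves an algebraic set preserves each of its components.

The pair $(X,D)$ has a finite algebraic Whitney stratification, and it is topologically locally trivial along each Whitney stratum~\cite{Mather,Ver}. In particular, a point can be moved to any nearby point of its Whitney stratum, along a short path, by an isotopy of $(X,D)$.

An isotopy $\psi$ of $(X,D)$ with $\psi_0=\mathrm{id}$ lifts to a unique isotopy $f^*\psi$ of $(X,D_1)$ that starts at the identity and satisfies $f\circ(f^*\psi)_t=\psi_t\circ f$. One lifts over $U$ and uses uniqueness of the completion of a covering~\cite{Fox}.

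A finite map from a normal germ onto a smooth germ is an isomorphism if it has no ramification divisor (purity of the branch locus). If all its ramification divisors lie over one smooth hypersurface, then in suitable coordinates it is $(u,w)\mapsto(u^e,w)$.

\subsection{Preimages of points}\label{ss:equi}
There is a probability measure $\mu$ on $X$, giving no mass to proper algebraic subsets, such that the uniform measures on $f^{-n}(x)$ converge to $\mu$ for every $x\in U$; see~\cite{BD} and~\cite[Section~1.4]{DS}.

If $H$ is an irreducible subvariety and $f^p(H)=H$, then the same holds for $f^p|_H$, with a measure on $H$, for all $x\in H$ outside a pluripolar set. This is the theorem of~\cite{Gue}, applied to a desingularization of $H$, on which $f^p$ has dynamical degrees $d^{pj}$.

Since $\|F(x)\|\asymp\|x\|^d$, the preimages of a compact subset of $\C^{k+1}\setminus\{0\}$ under all iterates of $F$ lie in one compact subset of $\C^{k+1}\setminus\{0\}$. In particular, the inverse branches of the iterates of $f$ on a ball in $U$ form a normal family~\cite{Ueda}.

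\subsection{Teichm\"uller maps}\label{ss:teich}
By an \emph{orbifold} we mean a compact Riemann surface with finitely many cone points and finitely many, but at least three, punctures. Its fundamental group is a Fuchsian group with trivial center.

Suppose that an isomorphism between the fundamental groups of two orbifolds matches the conjugacy classes of positively oriented loops around the punctures. Then it is induced, up to inner automorphisms, by a quasiconformal homeomorphism~\cite[Chapter~5]{ZVC}. Exactly one such homeomorphism has least dilatation, and it is called the \emph{Teichm\"uller map}. It is characterized by being conformal or having Beltrami coefficient $\kappa\bar q/|q|$, where $0<\kappa<1$ and $q$ is a meromorphic quadratic differential whose poles are simple and lie at punctures and cone points~\cite{Gar}. Lifts of Teichm\"uller maps to finite orbifold coverings are Teichm\"uller maps.

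\subsection{Subvarieties of tori}\label{ss:tori}
Let $V$ be an irreducible subvariety of an algebraic torus whose stabilizer, under translations, has dimension $m$. Then the cosets of subtori of dimension greater than $m$ that lie in $V$ are all contained in one proper closed subset of $V$; see~\cite[Section~3.3]{BG}. We also use that the group of invertible regular functions on an irreducible variety is finitely generated modulo constants.

\section{Special subvarieties}\label{s:special}

\subsection{Strata}
Let $\I$ be the group of isotopies $(\psi_t)_{0\le t\le1}$ of $(X,D)$ with $\psi_0=\mathrm{id}$. It acts on $X$ through $\psi_1$. The lift $f^*\psi$ preserves every component of $D_1$, and so it preserves $D$. Hence the groups $\I_n=(f^*)^n\I$ decrease. The orbits of $\I_n$ are the \emph{strata of level $n$}.

\begin{lemma}\label{l:strata}
There are finitely many strata of each level. Each is an irreducible locally closed subvariety and a topological manifold. The strata of level $n$ are the connected components of the sets $f^{-n}(S)$, where $S$ has level $0$. The map $f$ takes each stratum of level $n+1$ onto a stratum of level $n$ by a finite covering.
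\end{lemma}

\begin{proof}
A stratum $S$ of level $0$ is a union of connected Whitney strata. So there are finitely many such $S$, and they are constructible. Near a general point of a Whitney stratum of maximal dimension in $S$, the set $S$ is a locally closed manifold, $f^{-n}(S)\to S$ is a covering, and nearby points are reached by isotopies along short paths. An isotopy and its lift carry these properties to every other point of $S$.

Therefore $f^{-n}(S)\to S$ is a covering of manifolds, and the orbits of $\I_n$ are open in $f^{-n}(S)$. They are connected, so they are its components. A variety that is a connected manifold is irreducible.
\end{proof}

An irreducible closed subvariety $Z$ is \emph{special of level $n$} if it is invariant under $\I_n$. It is then the closure of a stratum $S_n(Z)$ of level $n$, and it is special of every higher level. Images of special subvarieties are special, and so are the components of their preimages and intersections. Every special subvariety is eventually mapped to one of level $0$, so it is preperiodic. (Related finiteness statements are in~\cite{Ast,DLTW,SZ2}.) The special hypersurfaces are the components of the $D_n$.

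The set $E$ is the complement of the union of the Zariski open sets $f^n(U)$, so it is algebraic. It is invariant under $\I$. It satisfies $f^{-1}(E)\subset E$, and hence $f^{-1}(E)=E$, because the chain $f^{-n}(E)$ stabilizes. By~\ref{ss:equi}, every point outside $E$ has a Zariski dense backward orbit.

\subsection{Symmetries}
For each special hypersurface $H$ choose an irreducible form $P_H$ defining it. Let $\wh\Phi_n=(P_H)_{H\subset D_n}$ be the resulting map from the cone over $U_n$ to an algebraic torus, and let $\wh V_n$ be the closure of its image. Let $\wh G$ be the preimage of $G$ in $GL_{k+1}(\C)$.

\begin{proposition}\label{pr:torus}
\begin{enumerate}
\item The group $\wh G$ is a torus. It has a surjective endomorphism $\rho$ with $F\circ\gamma=\rho(\gamma)\circ F$, and $\rho^p(\gamma)=\gamma^{d^p}$ for some $p\ge1$. The strata of all levels are $G$-invariant.
\item For large $n$, the weights of the forms $P_H$, $H\subset D_n$, generate a subgroup of finite index in the character group of $\wh G$.
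\item For large $n$, the map $\wh\Phi_n$ is generically finite, and the identity component of the stabilizer of $\wh V_n$ is the image of $\wh G$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $R=\C[x_0,\dots,x_k]$, and let $\mathfrak D_n$ be the $R$-module of polynomial vector fields tangent to the cone over $D_n$. We grade it so that linear fields have degree $0$. The pull-back $F^*\xi=(DF)^{-1}(\xi\circ F)$ multiplies degrees by $d$, and it induces an isomorphism
\begin{equation}\label{eq:log}
R\otimes_{F^*}\mathfrak D_n\cong\mathfrak D_{n+1}.
\end{equation}
Indeed, both modules are reflexive, since $F$ is flat. In codimension one $F$ has the form $(u,w)\mapsto(u^e,w)$, with $e=1$ off $D_{n+1}$, and there the claim is clear.

Let $\mathfrak g_n$ be the part of $\mathfrak D_n$ of degree $0$. We have $\mathfrak g_{n+1}\subset\mathfrak g_n$, and $F^*$ embeds $\mathfrak g_n$ in $\mathfrak g_{n+1}$. So every $\mathfrak g_n$ equals the Lie algebra $\mathfrak g$ of $\wh G$, and $F^*$ is an automorphism of $\mathfrak g$. Integrating its inverse, we get $\rho$. A path $\gamma_t$ in $G$ starting at the identity is the lift of $\rho^n(\gamma_t)$ by $f^n$. So it belongs to $\I_n$, and the strata are invariant.

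Since $F$ is onto and $\|F(x)\|\asymp\|x\|^d$, we have $\|\rho(\gamma)\|\asymp\|\gamma\|^d$. If $\gamma\ne1$ were unipotent, then $\|\gamma^j\|\asymp j^a$ with $1\le a\le k$, and the exponent for the unipotent element $\rho^n(\gamma)$ would be $ad^n$. This is impossible for large $n$. A connected linear algebraic group without non-trivial unipotent elements is a torus.

Choose coordinates that are eigenfunctions of $\wh G$, and let $\Pi$ be the convex hull of their weights. On one-parameter subgroups the norm estimate says that $\rho^*\Pi$ and $d\Pi$ have the same support function. Thus $\rho^*/d$ permutes the vertices of $\Pi$. The vertices span the space of characters, so $\rho^*/d$ has finite order $p$.

(2) Let $\chi$ be a vertex of $\Pi$, and let $x_i$ have weight $\chi$. The form $x_i\circ F^p$ has degree $d^p$ and weight $d^p\chi$, so it involves only coordinates of weight $\chi$. Thus $DF^p$ is block triangular. The determinant of the block of $\chi$ divides $\det DF^p$, so it is a product of forms $P_H$, up to a constant. Its weight is a positive multiple of $\chi$.

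(3) Let $\mathfrak a_n$ be the complex vector space of rational vector fields $\xi$ such that $\xi(P_H)/P_H$ is constant for all $H\subset D_n$. Let $\mathfrak n_n$ be the subspace where all these constants vanish. Then $\mathfrak n_n$ is the kernel of $d\wh\Phi_n$ over $\C(x)$, and $\mathfrak a_n/\mathfrak n_n$ is the Lie algebra of the stabilizer of $\wh V_n$. So the decreasing sequences $\mathfrak n_n$ and $\mathfrak a_n$ stabilize, at $\mathfrak n$ and $\mathfrak a$, say. We have $\mathfrak g\subset\mathfrak a$, and we must show that $\mathfrak a=\mathfrak g$ and $\mathfrak n=0$.

Let $\mathcal K$ be the $\C(x)$-span of $\mathfrak a$. The map $\wh\Phi_n\circ F$ is the composition of $\wh\Phi_{n+1}$ with a monomial map, which takes the stabilizer of $\wh V_{n+1}$ into that of $\wh V_n$. Hence $DF$ takes $\mathcal K_x$ into $\mathcal K_{F(x)}$ for general $x$, and these spaces have the same dimension. Put $M_n=\mathcal K\cap\mathfrak D_n$. This is a graded module, and \eqref{eq:log} and flatness give $R\otimes_{F^*}M_n\cong M_{n+1}$.

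Choose a basis of $\mathcal K$ in $\mathfrak a$. For all but finitely many special hypersurfaces $H$, its elements are regular and independent at a general point of $H$. They are then tangent to $H$, and so is every polynomial field in $\mathcal K$. Consequently $M_n$ is one module $M$ for all large $n$.

The finite-dimensional graded space $M/(x_0,\dots,x_k)M$ is therefore isomorphic to itself with all degrees multiplied by $d$. So $M$ is generated in degree $0$, and $\mathfrak g$ spans $\mathcal K$.

Write $\xi\in\mathfrak a$ as $\sum a_i\xi_i$, where the $\xi_i$ form a basis of $\mathfrak g$ and the $a_i$ are rational functions. If $\chi_H$ is the weight of $P_H$, then $\xi(P_H)/P_H=\sum a_i\chi_H(\xi_i)$. By (2), the $a_i$ are constants, and they vanish if $\xi\in\mathfrak n$.
\end{proof}

We fix $s$ so large that (2) and (3) hold for all $n\ge s-1$, both for $f$ and, later, for $g$. Dividing the target of $\wh\Phi_s$ by the image of the scalars, and then by the image of $G$, we get maps
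\[\Phi:U_s\to\mathbb T,\qquad\Psi:U_s\to\mathbb T/G\]
to algebraic tori. Let $V$ and $Q$ be the closures of their images. The map $\Phi$ is generically finite, and the stabilizer of $V$ has dimension $m$. The variety $Q$ has dimension $k-m$ and finite stabilizer.

Since $\Phi$ is equivariant, $G$ acts properly on $U_s$. Every point outside $E$ has an iterated preimage in $U_s$, so its orbit has dimension $m$.

\begin{defi}
A \emph{special point} is a special subvariety of dimension $m$ not contained in $E$. A \emph{special curve} is a special subvariety of dimension $m+1$ not contained in $E$.
\end{defi}

A special point is thus the closure of one orbit.

\subsection{Walls}
Let $Z\not\subset E$ be special, with normalization $Z^\nu$. For $N,n\ge0$ consider
\begin{equation}\label{eq:product}
\{(a,b)\in Z\times X:\ f^N(a)=f^n(b)\}.
\end{equation}
Since $f^n$ is finite and open, each component of this set is finite and surjective over $Z$. A \emph{test cover} $\wt Z$ is the normalization of a component whose image under $b$ is not contained in $D_s$. A prime divisor of $\wt Z$ is \emph{critical} if $\wt Z\to Z^\nu$ is ramified along it, or if $b$ maps it into $D_s$. The images in $Z$ of the critical divisors of all test covers are the \emph{walls} of $Z$.

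Walls are special. Indeed, by Lemma~\ref{l:strata}, for large $l$ the set~\eqref{eq:product} is a covering over $S_l(Z)$, and $b$ maps each component of this covering into a stratum of level $s$. So the walls that come from~\eqref{eq:product} are components of $Z\setminus S_l(Z)$.

\begin{lemma}\label{l:walls}
A special subvariety $Z\not\subset E$ of dimension $j>m$ has infinitely many walls.
\end{lemma}

\begin{proof}
Let $f^l(Z)$ be periodic, of period $p$. Its iterated preimages are Zariski dense. So, by~\ref{ss:tori}, some $f^{-n}(f^l(Z))$ has a component $Z^*\not\subset D_s$ such that the closure of $\Phi(Z^*)$ has dimension $j$ and is not a coset of a subtorus. The tangent spaces of $\Phi(Z^*)$ are then not all translates of one subspace. Hence there are two invariant $j$-forms on $\mathbb T$ whose pull-backs $\omega_1,\omega_2$ to $Z^*$ have a non-constant ratio $\psi$.

For each $N=l+ip$ choose a test cover that is mapped by $b$ onto $Z^*$. Its degree over $Z$ is at most $d^{kn}$.

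Suppose that $Z$ has finitely many walls, and let $Z^\circ$ be their complement in the smooth locus of $Z$. The chosen covers are unramified over $Z^\circ$, and $\pi_1(Z^\circ)$ is finitely generated. So infinitely many of them are isomorphic to one cover $a:\wt Z\to Z$. Write $b_N:\wt Z\to Z^*$ for the second projections.

Each $b_N$ maps $a^{-1}(Z^\circ)$ into $U_s$. So $b_N^*\omega_1$ and $b_N^*\omega_2$ are linear combinations of forms $d\log u_1\wedge\dots\wedge d\log u_j$, where the $u_i$ are invertible on $a^{-1}(Z^\circ)$. These forms span a finite-dimensional space. Hence the polar divisor of $\psi\circ b_N$ has bounded degree with respect to $L=a^*\OO(1)$.

On the other hand, $b_N^*\OO(1)$ is numerically equivalent to $\lambda L$, where $\lambda=d^{N-n}$. So $\deg b_N$ is a fixed positive multiple of $\lambda^j$, and the degree of the polar divisor is a fixed positive multiple of $\lambda^j\lambda^{1-j}=\lambda$. This is unbounded, a contradiction.
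\end{proof}

\begin{lemma}\label{l:diamond}
Let $Y\subset Z$ be special, with $Y\not\subset E$ and $\dim Y=\dim Z-1$. Then every wall of $Y$, with finitely many exceptions, is a component of the intersection of $Y$ with a wall of $Z$ different from $Y$.
\end{lemma}

\begin{proof}
There is a dense Zariski open subset of $Y$ over which $Y$ and $Z^\nu$ are smooth, and the preimage of $Y$ in $Z^\nu$ is a smooth hypersurface, \'etale over $Y$. Let $A$ be a wall of $Y$ that meets this subset. It comes from a critical divisor $\wt A$ of a test cover $\wt Y$.

The component of the fiber product that defines $\wt Y$ lies in a component of~\eqref{eq:product}, with the same $N$ and $n$. This gives a test cover $\wt Z$ and a prime divisor $\wh Y\subset\wt Z$ whose normalization is finite and surjective over $\wt Y$. Take a point of this normalization over a general point of $\wt A$, and let $x$ be its image in $\wt Z$.

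Suppose that all critical divisors of $\wt Z$ through $x$ lie over $Y$. By~\ref{ss:top}, near $x$ the map $\wt Z\to Z^\nu$ is $(u,w)\mapsto(u^e,w)$, with $\wh Y=\{u=0\}$. Then $\wh Y\to Y$ is \'etale at $x$, so $\wt Y\to Y$ is unramified along $\wt A$. Moreover $b(x)\notin D_s$, since otherwise the hypersurface $b^{-1}(D_s)$ would have to contain $\wh Y$. This contradicts the choice of $\wt A$.

So some critical divisor through $x$ does not lie over $Y$. As $\wt Z$ has finitely many critical divisors, the image of one such divisor contains $A$.
\end{proof}

\subsection{The web of special curves}
A \emph{flag} is a chain $Z_0\subset\dots\subset Z_j$ of special subvarieties with $\dim Z_i=m+i$ and $Z_0\not\subset E$. Only finitely many walls of a subvariety $Z\not\subset E$ lie in $E$. So, by Lemma~\ref{l:walls}, there are flags that end in $X$. In particular, $m$ is the least dimension of a special subvariety not contained in $E$.

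Consider the special points that are not contained in $D_s$. Two of them are \emph{linked} if they are joined by a finite chain of such points in which any two neighbors lie on a common special curve.

\begin{proposition}\label{pr:web}
Let $Z_0\subset\dots\subset Z_j$ be a flag with $Z_0\not\subset D_s$. Then the special points of $Z_j$ that are linked to $Z_0$ are Zariski dense in $Z_j$.
\end{proposition}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. The special curve $Z_1$ has infinitely many walls $Y_0\not\subset D_s$, and they are linked to $Z_0$. By Lemma~\ref{l:diamond}, applied $j-1$ times, all but finitely many of them begin a flag $Y_0\subset\dots\subset Y_{j-1}$ in which $Y_i$ is a wall of $Z_{i+1}$ and $Y_{i-1}$ is a component of $Y_i\cap Z_i$.

The correspondence $Y_0\mapsto Y_{j-1}$ is finite-to-one, so we get infinitely many hypersurfaces $Y_{j-1}$ of $Z_j$. By induction, the special points linked to $Z_0$ are dense in each of them.
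\end{proof}

\section{The equivalence on special curves}\label{s:curves}

\subsection{Matching the special subvarieties}\label{ss:match}
Let $h_t$ be an equivalence between $f$ and $g$. Write $h_t=h_0\circ\psi_t$ with $\psi\in\I$, and put $h_{n+t}=h_n\circ((f^*)^n\psi)_t$. This extends $h_t$ to all $t\ge0$, and
\[h_t\circ f=g\circ h_{t+1}.\]
The map $h_n$ conjugates $\I_n$ to $\I_n'$. If $Z$ is special of level $n$, then $Z'=h_t(Z)$ is special for $g$ and does not depend on $t\ge n$. The bijection $Z\mapsto Z'$ preserves inclusions and dimensions, satisfies $f(Z)'=g(Z')$, and matches $E$ with $E'$. In particular $m=m'$.

The map $h_n$ acts trivially on the cohomology of $X$, and it takes the fundamental class of $Z$ to plus or minus that of $Z'$. Degrees are positive, so $h_n:Z\to Z'$ preserves orientation and $\deg Z=\deg Z'$. Consequently, $h_n$ takes a \emph{meridian} (a small positively oriented transversal loop) of a special hypersurface $H$ to a loop homotopic to a meridian of $H'$. The same holds for the divisors of $Z^\nu$ that lie outside $S_n(Z)$. The ramification index of $f$ along $H$ is a local degree, so it equals that of $g$ along $H'$.

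A \emph{unit} is a rational function $\phi=\prod P_H^{n_H}$ of degree zero. We put $\phi'=\prod P_{H'}^{n_H}$. The first homology group of the complement of a hypersurface in $X$ is generated by meridians. So, for large $n$, the functions $\phi$ and $\phi'\circ h_n$ are homotopic as maps to $\C^*$ on the complement of the divisor of $\phi$.

A unit is $G$-invariant exactly when it is null-homotopic on an orbit outside its divisor, and we can take the dense orbit of a special point. Hence $\phi$ is $G$-invariant if and only if $\phi'$ is $G'$-invariant. The maps $\Psi$ and $\Psi'$ therefore take values in the same torus. For a special point $O\not\subset D_s$ we put
\[c(O)=\Psi'(O')/\Psi(O).\]

\subsection{Teichm\"uller maps on special curves}
For every special curve $Z$ let $C_Z$ be the compact Riemann surface with function field $\C(Z)^G$, and let $\bar f:C_Z\to C_{f(Z)}$ be the map induced by $f$.

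Give $S_n(Z)$ the complex structure of its normalization, to which it is homeomorphic. It is then smooth, since its singular locus is invariant and has dimension less than $m$. The action of $G$ on it is proper, because it has an equivariant finite covering by a stratum contained in $U_s$.

The quotient $\OO_n(Z)=S_n(Z)/G$ is the complement of a finite set in $C_Z$, with cone points at the multiple orbits. By Lemma~\ref{l:walls} it has at least three punctures for large $n$, and we consider only such $n$. The homomorphism from $\pi_1(S_n(Z))$ to the orbifold fundamental group of $\OO_n(Z)$ is onto. Its kernel comes from the fundamental group of a general orbit, so it is central, and hence it equals the center. Thus $h_n$ induces an isomorphism between the fundamental groups of $\OO_n(Z)$ and $\OO_n(Z')$.

Let $Y$ be a prime divisor of $Z^\nu$ outside $S_n(Z)$. If $Y$ dominates $C_Z$, its meridian is trivial in $\OO_n(Z)$. Otherwise $Y$ lies over a point $y\in C_Z$, and its meridian is a positive power of the loop around $y$. It has infinite order exactly when $y$ is a puncture.

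Every puncture $y$ arises in this way: a non-constant function on $C_Z$ with its only pole at $y$ has a polar divisor on $Z^\nu$. Since $h_n$ matches meridians, our isomorphism matches the positive loops around punctures. Let
\[\tau_{Z,n}:C_Z\to C_{Z'}\]
be its Teichm\"uller map, extended over the punctures.

The proof of the next proposition is Thurston's argument, see~\cite{DH}.

\begin{proposition}\label{pr:tau}
For large $n$ the map $\tau_Z=\tau_{Z,n}$ does not depend on $n$, and $\tau_{f(Z)}\circ\bar f=\bar g\circ\tau_Z$. If $Z$ is periodic and $\tau_Z$ is not conformal, then $Z$ is flexible.
\end{proposition}

\begin{proof}
Let $K(Z,n)$ be the dilatation of $\tau_{Z,n}$. The map $\bar f:\OO_{n+1}(Z)\to\OO_n(f(Z))$ is an orbifold covering, and $h_n\circ f=g\circ h_{n+1}$. So $\tau_{Z,n+1}$ is a lift of $\tau_{f(Z),n}$, and
\[K(Z,n+1)=K(f(Z),n).\]

The maps $h_{n+1}$ and $h_n$ are isotopic on $S_n(Z)$. Hence the isomorphisms at levels $n+1$ and $n$ commute with the surjections $\pi_1(\OO_{n+1})\to\pi_1(\OO_n)$. The order of the image of a small loop tells whether a puncture of $\OO_{n+1}$ is a puncture, a cone point or an ordinary point of $\OO_n$. So $\tau_{Z,n+1}$ is also a homeomorphism $\OO_n(Z)\to\OO_n(Z')$ inducing the isomorphism of level $n$. Thus
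\[K(Z,n)\le K(Z,n+1),\]
with equality only if the two maps coincide. Since $Z$ is preperiodic, the two displayed relations show that $K(Z,n)$ is eventually constant. This proves the first claim.

Let $Z$ have period $p$ and return map $r$. The map $f^p$ has degree $d^{p(m+1)}$ on $Z$ and degree $d^{pm}$ on a general orbit, so $r$ has degree $d^p$. If $\tau_Z$ is not conformal, then its Beltrami coefficient $\kappa\bar q/|q|$ is $r$-invariant. So the meromorphic function $r^*q/q$ is positive, hence constant, and comparing areas gives $r^*q=d^pq$.

Every preimage of a zero of $q$ is a zero. If there were zeros, $r$ would permute them and be totally ramified at each, so the order of $q$ would strictly decrease along a cycle. Hence $q$ has no zeros. Then $C_Z$ is a torus, or a sphere on which $q$ has four simple poles. In the flat coordinate of $q$ we have $r(z)=\pm d^{p/2}z+b$, and a real number that maps a lattice into itself is an integer.
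\end{proof}

\begin{lemma}\label{l:constant}
Suppose that $\tau_Z$ is conformal. If $\phi$ is an invariant unit whose divisor does not contain $Z$, then $(\phi'\circ\tau_Z)/\phi$ is constant on $C_Z$. Moreover, $c(O)$ is the same for all special points $O\subset Z$ that are not contained in $D_s$.
\end{lemma}

\begin{proof}
The functions $\phi$ and $\phi'\circ h_n$ are homotopic on $S_n(Z)$. So the meromorphic functions $\phi$ and $\phi'\circ\tau_Z$ have the same winding number around every puncture. They have no other zeros or poles, so they are proportional.

A divisor of $Z^\nu$ over $O$ lies over a point $y\in C_Z$. Since $G$ acts properly on $U_s$, distinct orbits in $Z^\nu$ over $U_s$ have distinct images in $C_Z$. So $y$ is a puncture of $\OO_n(Z)$ for large $n$. Comparing meridians, we see that the corresponding divisor over $O'$ lies over $\tau_Z(y)$. Thus $\phi'(O')/\phi(O)=\phi'(\tau_Z(y))/\phi(y)$ for every coordinate $\phi$ of $\Psi$.
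\end{proof}

\section{Construction of the conjugacy}\label{s:conjugacy}

The aim of this section is to prove the following criterion.

\begin{proposition}\label{pr:criterion}
Let $\Ss$ be a non-empty set of special points that is closed under taking images and components of preimages. Suppose that $c(O)Q=Q'$ for all $O\in\Ss$ not contained in $D_s$. Then $f$ and $g$ are conjugate by a projective transformation.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}, assuming Proposition~\ref{pr:criterion}]
The maps $\tau_Z$ are given by Proposition~\ref{pr:tau}. Suppose that they are conformal for all periodic special curves. Then they are conformal for all special curves.

Let $\Ss$ be the set of special points that begin a flag ending in $X$. It is non-empty and closed under images and components of preimages. Let $O\in\Ss$ and $O\not\subset D_s$. By Lemma~\ref{l:constant}, we have $c(O)\Psi(O_1)=\Psi'(O_1')\in Q'$ for all $O_1$ linked to $O$. By Proposition~\ref{pr:web}, these $O_1$ are dense in $X$. So $c(O)Q\subset Q'$, and equality follows by dimension.
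\end{proof}

For the rest of the section we assume the hypotheses of Proposition~\ref{pr:criterion}.

\subsection{The fields of invariant functions}
We start with a form of the area argument of~\cite{BD}.

\begin{lemma}\label{l:short}
Let $\gamma$ be a path in $U$, and let $\varepsilon>0$. The proportion of the lifts of $\gamma$ by $f^n$ that have diameter greater than $\varepsilon$ tends to zero.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ lies in a ball $B\subset U$. Let $\omega$ be the Fubini--Study form. The $d^{kn}$ inverse branches $\beta$ of $f^n$ on $B$ satisfy
\[\sum_\beta\int_B\beta^*\omega\wedge\omega^{k-1}\le\int_X\omega\wedge(f^n)^*\omega^{k-1}=d^{(k-1)n}.\]
By normality, the integrals for those $\beta$ with $\operatorname{diam}\beta(\gamma)>\varepsilon$ are bounded below by a positive constant.
\end{proof}

Take the Zariski closure of $\bigcup_{O\in\Ss}O\times O'$ in $X\times X$, and let $W$ be the union of its components that dominate the first factor. The set $W$ is non-empty and invariant under $G\times G'$, and $(f\times g)(W)\subset W$.

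Since $Q$ has finite stabilizer, $c$ takes finitely many values on $\Ss$. So each component of $W$ satisfies an equation $\Psi'(x')=c\Psi(x)$ with $cQ=Q'$. General fibers of $\Psi$ and $\Psi'$ are finite unions of orbits. Hence each component has dimension $k+m$ and dominates the second factor as well. In particular, the definition of $W$ is symmetric in $f$ and $g$.

Put $K=\C(X)^G$ and $K'=\C(X)^{G'}$.

\begin{lemma}\label{l:field}
There is an isomorphism $\theta:K'\to K$ such that $(\theta\psi)(x)=\psi(x')$ for general $(x,x')\in W$. It satisfies $\theta(\psi\circ g)=(\theta\psi)\circ f$. If $\phi$ is an invariant unit with divisor in $D_s$, then $\theta\phi'$ is proportional to $\phi$.
\end{lemma}

\begin{proof}
Let $B'=U_s'/G'$, which is an affine variety. Choose a dense Zariski open set $X^*\subset U_s$ over which the following hold:
\begin{itemize}
\item the sets $O\times O'$, $O\in\Ss$, lie in $W$;
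\item the fibers of $W$ meet $D_s'$ in dimension less than $m$;
\item the image $\overline W$ of $W$ in $X^*\times B'$ is a finite unramified covering of $X^*$.
\end{itemize}
If $x\in X^*$ lies in $O\in\Ss$, let $\sigma(x)\in\overline W$ be the point given by $x$ and $O'$.

Let $\gamma$ be a path in $X^*$ between two such points $x$ and $y$, whose special points have level $l$. We claim that the lift of $\gamma$ to $\overline W$ that starts at $\sigma(x)$ ends at $\sigma(y)$.

The correspondence $\gamma_n\mapsto h_{l+n}(\gamma_n)$ is a bijection from the lifts of $\gamma$ by $f^n$ to the lifts of $h_l(\gamma)$ by $g^n$. Apply Lemma~\ref{l:short} and~\ref{ss:equi} to both maps. We find lifts $\gamma_n$, from $x_n$ to $y_n$, such that the diameters of $\gamma_n$ and $h_{l+n}(\gamma_n)$ tend to zero, while $x_n$ and $h_{l+n}(x_n)$ stay in compact subsets of $X^*$ and $U_s'$, respectively.

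Then $\sigma(x_n)$ and $\sigma(y_n)$ stay in a compact subset of $\overline W$ and approach each other. So, for large $n$, they are joined by a lift of $\gamma_n$ to $\overline W$. Apply $(f\times g)^n$ to this lift. We get a continuous family of $m$-dimensional orbits in the fibers of $W$ over $\gamma$. These orbits lie in $U_s'$ by the choice of $X^*$, so they form a lift of $\gamma$ from $\sigma(x)$ to $\sigma(y)$. The claim is proved.

Taking $x=y$, we see that the component of $\overline W$ through $\sigma(x)$ has degree one. It contains all the points $\sigma(y)$, which are Zariski dense in $\overline W$. So $\overline W$ is the graph of a $G$-invariant rational map, which defines $\theta$. By symmetry, $\theta$ is invertible. The remaining statements follow from the invariance of $W$ and from the equation $\Psi'=c\Psi$.
\end{proof}

\begin{lemma}\label{l:near}
Let $x\in U$, and let $\beta$ be a path in $U'$ that starts at $h_0(x)$. For $x_n\in f^{-n}(x)$ let $x_n'$ be the end of the lift of $\beta$ by $g^n$ that starts at $h_n(x_n)$. Then the average over $x_n$ of $\dist((x_n,x_n'),W)$ tends to zero.
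\end{lemma}

\begin{proof}
Join $x$ by a path $\gamma$ in $U$ to a point $y$ of a member of $\Ss$ of level $l$. Let $y_n$ be the end of the lift of $\gamma$ from $x_n$. The point $x_n'$ is joined to $h_{l+n}(y_n)$ by a lift of one fixed path in $U'$. This path runs backwards along $\beta$, then along $h_0(\gamma)$, and then along $h_t(y)$ for $0\le t\le l$. For a proportion of the points that tends to one, we have $y_n\in X^*$, and hence $(y_n,h_{l+n}(y_n))\in W$. It remains to apply Lemma~\ref{l:short}.
\end{proof}

\subsection{Totally invariant hypersurfaces}

\begin{lemma}\label{l:discs}
Let $H$ be an irreducible hypersurface with $f^{-p}(H)=H$ for some $p\ge1$. Then $H\subset D$, and $\ord_H\theta\psi=\ord_{H'}\psi$ for all non-zero $\psi\in K'$.
\end{lemma}

\begin{proof}
We can choose an equation $P$ of $H$ with $P\circ F^p=P^{d^p}$. So $H$ is critical for $f^p$ and lies in $D$. Choose an equation $P'$ of $H'$ in the same way. Write
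\[\theta\psi=P^ja/b,\qquad\psi=(P')^{j'}a'/b',\]
where the forms $a,b$ are prime to $P$, and $a',b'$ are prime to $P'$. Clearing denominators in $(\theta\psi)(x)=\psi(x')$, we get a bihomogeneous polynomial $R(x,x')$ that vanishes on $W$.

Let $\alpha$ be a small holomorphic disc, parametrized by $|\zeta|\le1$, that meets $D$ only at its center, transversally. We take the center at a smooth point of $D$ in $H$ whose preimages equidistribute in $H$, as in~\ref{ss:equi}. Let $n$ run over multiples of $p$. Near every preimage of $\alpha(0)$ the map $f^n$ has the form $(u,w)\mapsto(u^{d^n},w)$. So there are exactly $d^{kn}$ holomorphic discs $\alpha_n$ with
\begin{equation}\label{eq:discs}
f^n(\alpha_n(\zeta))=\alpha(\zeta^{d^n}).
\end{equation}
For fixed $\zeta\ne0$, the points $\alpha_n(\zeta)$ run once over the fiber of $f^n$. Each preimage of $\alpha(0)$ is the center of $d^n$ of these discs. Choose $\alpha'$ and define the discs $\alpha_n'$ in the same way for $H'$.

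On the unit circle, $h_0\circ\alpha$ is homotopic to $\alpha'$ in $U'$. Substitute $\zeta^{d^n}$ in this homotopy, and lift it by $g^n$, starting from $h_n\circ\alpha_n$. The lift ends at the boundary of one of the discs $\alpha_n'$, and this matches the two sets of discs bijectively. By Lemma~\ref{l:near} and dominated convergence, the average over the matched pairs of
\[\int_{|\zeta|=1}\dist\bigl((\alpha_n(\zeta),\alpha_n'(\zeta)),W\bigr)\,|d\zeta|\]
tends to zero. So we can choose one pair for each large $n$ such that this integral tends to zero, and the centers stay in compact subsets of $H\setminus\{ab=0\}$ and $H'\setminus\{a'b'=0\}$.

Lift all the discs to $\C^{k+1}\setminus\{0\}$ so that~\eqref{eq:discs} holds for $F$, and its analogue holds for $F'$. By~\ref{ss:equi}, the lifts stay in a compact subset of $\C^{k+1}\setminus\{0\}$. A subsequence converges on the open disc to maps $\alpha_\infty$ and $\alpha_\infty'$. The holomorphic functions $R(\alpha_n,\alpha_n')$ tend to zero in $L^1$ on the circle, so $R(\alpha_\infty,\alpha_\infty')=0$ by the Cauchy formula.

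From $P(\alpha_n(\zeta))^{d^n}=P(\alpha(\zeta^{d^n}))$ we get $|P(\alpha_\infty(\zeta))|=|\zeta|$, and similarly for $P'$. The forms $a,b,a',b'$ do not vanish at the centers of the limit discs. Comparing orders at $\zeta=0$, we get $j=j'$.
\end{proof}

\subsection{The linear map}

\begin{proof}[Proof of Proposition~\ref{pr:criterion}]
We extend $\theta$ to a finitely valued map $\eta$ of $\C^{k+1}$, and then show that $\eta$ has no poles and does not branch.

Choose coordinates $y_0,\dots,y_k$ that are eigenfunctions of $\wh G'$. Let $\M'$ be the multiplicative group of non-zero rational eigenfunctions of $\wh G'$. Choose Laurent monomials $t_0,\dots,t_m$ whose weights form a basis of the character group. Then $\C(y)=K'(t_0,\dots,t_m)$, and $\M'$ is generated by $(K')^*$ and the $t_j$.

By Proposition~\ref{pr:torus}(2), there is $e\ge1$ such that $t_j^e=\psi_j\phi_j'$, where $\psi_j\in K'$ and $\phi_j'$ is a product of powers of forms $P_{H'}$ with $H\subset D_{s-1}$. Let $\phi_j$ be the same product of the forms $P_H$. By~\ref{ss:match}, the weights of the $\phi_j$ are independent, so the $\phi_j$ are algebraically independent over $K$. The formulas
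\[\psi\circ\eta=\theta\psi\quad(\psi\in K'),\qquad t_j\circ\eta=(\theta\psi_j\cdot\phi_j)^{1/e}\]
therefore define a dominant algebraic map $\eta$, whose branches differ by elements of $\wh G'$ of order dividing $e$.

For $u\in\M'$, the function $(u\circ\eta)^e$ is a rational eigenfunction of $\wh G$ of degree $e\deg u$. So $u\circ\eta$ has a well-defined divisor with rational coefficients. For $H\subset D_s$, the form $P_{H'}^e$ is the product of an invariant unit and powers of the $\phi_j'$. So Lemma~\ref{l:field} gives
\begin{equation}\label{eq:forms}
P_{H'}\circ\eta=\mathrm{const}\cdot P_H\qquad(H\subset D_s).
\end{equation}

Fix branches of $\eta\circ F$ and $F'\circ\eta$. They pull back the elements of $K'$ in the same way. By~\eqref{eq:forms} and the equality of ramification indices, they pull back each $\phi_j'$, and hence each $t_j$, to proportional functions. Therefore
\begin{equation}\label{eq:eta}
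\eta\circ F=\gamma\circ F'\circ\eta\quad\text{for some }\gamma\in\wh G'.
\end{equation}

Let $\Delta$ be the divisor whose coefficient at a prime divisor $H$ is $\min_i\ord_H(y_i\circ\eta)$. By~\eqref{eq:eta} we have $\|\eta\circ F\|\asymp\|\eta\|^d$, so $F^*\Delta=d\Delta$. Thus every component $H$ of $\Delta$ is totally invariant under an iterate of $f$. For such $H$, Lemma~\ref{l:discs} and~\eqref{eq:forms} give
\begin{equation}\label{eq:orders}
\ord_H(u\circ\eta)=\ord_{H'}u\qquad(u\in\M').
\end{equation}
Since $\min_i\ord_{H'}y_i=0$, we conclude that $\Delta=0$. So $\eta$ has no poles.

Pull-back by $\eta$ maps $\wh G'$-invariant $\Q$-divisors to $\wh G$-invariant ones. It is determined by $\theta$ and by $H'\mapsto H$, so it is an isomorphism whose inverse is obtained by exchanging $f$ and $g$. By the previous paragraph, both the map and its inverse preserve effective divisors. So they take prime divisors to multiples of prime divisors. Together with~\eqref{eq:forms}, this shows that~\eqref{eq:orders} holds for every component $H$ of $D$.

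Let $\Xi$ be the union of the prime divisors along which $u\circ\eta$ has non-integral order for some $u\in\M'$. It is a finite union, since it is enough to test $u=t_j$. It has no component in $D$, so $F^*\Xi$ is reduced. By~\eqref{eq:eta}, every component of $F^*\Xi$ lies in $\Xi$. Hence $d\deg\Xi\le\deg\Xi$, and $\Xi$ is empty.

Consequently each $y_i\circ\eta$ is a polynomial, homogeneous of degree one. So $\eta$ is an invertible linear map. By Proposition~\ref{pr:torus}(1), there is $\delta\in\wh G'$ with $\rho'(\delta)\delta^{-1}=\gamma$. Then~\eqref{eq:eta} shows that $\delta\circ\eta$ conjugates $F$ to $F'$.
\end{proof}

\section{Endomorphisms of the plane}\label{s:plane}

\begin{proof}[Proof of Theorem~\ref{th:plane}]
Let $g$ be equivalent to $f$ but not projectively conjugate to it. By Theorem~\ref{th:main} there is a flexible periodic special curve, so $m\le1$.

Suppose that $m=1$. The only special curve is $X$, and the polytope $\Pi$ in the proof of Proposition~\ref{pr:torus} is a segment. Assume first that the coordinates $x,y,z$ have distinct weights, with $y$ in the middle. Then an iterate of $F$ takes $x$ and $z$ to multiples of their powers, and $K$ is generated by a monomial $y^{i+j}/x^iz^j$ with $i,j>0$. This iterate acts on $C_X$ as a polynomial, which is not a Latt\`es map.

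So there are two weights, of multiplicities two and one. They are not exchanged by $\rho^*/d$, since $F$ is finite. Then $f$ has the form given in case (1).

Suppose now that $m=0$. The special curves are the components of the $D_n$ that do not lie in $E$. For each of them, $\tau_Z$ agrees with $h_n$ at the punctures. Call $Z$ \emph{good} if $\tau_Z$ is conformal, and \emph{bad} otherwise. Both classes are closed under images and components of preimages, so each is empty or infinite.

There is a bad curve. Since all backward orbits of a Latt\`es map are dense, bad curves do not meet $E$. By B\'ezout's theorem, $E$ is finite. If there are no good curves, then all components of $D$ are bad, and we are in case (2). Assume that good curves exist. We derive a contradiction in each of two cases.

\emph{No good curve meets $E$.} Let $B$ be the set of points that lie on infinitely many good curves. It consists of special points and is closed under images and preimages. If $B\ne\emptyset$, put $\Ss=B$. If $B=\emptyset$, let $\Ss$ be the set of all special points on good curves. In this case, by B\'ezout's theorem, each good curve not contained in $D_s$ meets infinitely many good curves outside $D_s$.

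With either choice, Lemma~\ref{l:constant} shows that for $O\in\Ss\setminus D_s$ there are infinitely many curves $Y$ with $c(O)\Psi(Y)\subset Q'$. So $c(O)Q=Q'$, and Proposition~\ref{pr:criterion} gives a conjugacy, a contradiction.

\emph{Some good curve meets $E$.} Take distinct bad curves $Z_1,Z_2$, and put
\[\phi=P_{Z_1}^{\deg Z_2}/P_{Z_2}^{\deg Z_1}.\]
Suppose that $\phi$ is constant on every other bad curve. Then the points that lie on infinitely many bad curves form a non-empty subset of $Z_1\cap Z_2$. This finite set is closed under preimages, so it lies in $E$, which is impossible. Hence $\phi$ is non-constant on some third bad curve $Z$.

On a good curve $Y$ through a point $x\in E$, the function $(\phi'\circ\tau_Y)/\phi$ equals the constant $\phi'(x')/\phi(x)$, by Lemma~\ref{l:constant}. The union of the good curves that meet $E$ is closed under preimages and meets the periodic images of $Z$. So it meets $Z$ in a set that is dense in the usual topology. On this set $(\phi'\circ\tau_Z)/\phi$, where defined, takes finitely many values. Hence it is constant, and $\tau_Z$ is holomorphic, a contradiction.
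\end{proof}

\begin{corollary}
Let $f$ be a post-critically finite endomorphism of $\PP^2$ that has non-empty Fatou set, or that extends a polynomial map of $\C^2$. Then $f$ fails to be rigid if and only if it is as in Theorem~\ref{th:plane}\,\textup{(1)}.
\end{corollary}

\begin{proof}
In case (2) the map is not polynomial, since $E$ is empty. A superattracting cycle would meet a periodic component of $D$ and attract an open subset of it, which is impossible for a Latt\`es map. So the Fatou set is empty, since by~\cite{Rong} it consists of superattracting basins.

Conversely, let $f$ be as in case (1). Take a real-affine conjugacy $h$ between $[P:Q]$ and a flexible Latt\`es map $[P':Q']$ that is not M\"obius conjugate to it. Lift $h$ to $\C^*$-equivariant homeomorphisms $h_0,h_1$ of $\C^2$ with $h_0\circ(P,Q)=(P',Q')\circ h_1$. They differ by a map $\PP^1\to\C^*$, which is null-homotopic. Their extensions to $\PP^2$ therefore give an equivalence between $f$ and $[P':Q':z^d]$. These two maps are not projectively conjugate, since $z=0$ is the only totally invariant line of each.
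\end{proof}

Non-rigid maps in case (2) are given by symmetric squares of flexible Latt\`es maps of the sphere. They act on $\operatorname{Sym}^2\PP^1=\PP^2$ and are conjugated by the homeomorphisms $\operatorname{Sym}^2h$.

\section{Miscellany}

\subsection{Two criteria}
The following conditions can be checked without finding the strata.

\begin{corollary}
A post-critically finite endomorphism $f$ of $\PP^k$ is rigid in each of the following cases.
\begin{enumerate}
\item The map has a totally invariant hypersurface (for instance, it extends a polynomial map of $\C^k$), and only finitely many projective transformations preserve $D$.
\item For every $n\ge1$, no fixed point of $f^n$ has an eigenvalue $\pm d^{n/2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Here $m=0$. The hypersurface lies in $E$, and it meets every periodic special curve in a non-empty finite set. So every return map has a finite backward orbit and is not a Latt\`es map.

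(2) Suppose that $Z$ is flexible, of period $p$. Over all but finitely many points of $C_Z$ there is exactly one $m$-dimensional orbit in $Z$, along which $Z$ is smooth and the projection to $C_Z$ is a submersion. Take such a point that is periodic for the return map and is not a branch value of the Latt\`es covering. Its orbit is invariant under some $f^n$, where $p$ divides $n$. It contains a fixed point of $f^n$, because $\gamma\mapsto\rho^n(\gamma)\gamma^{-1}$ is onto. At this point the derivative acts on the tangent space of $Z$, modulo that of the orbit, by $\pm d^{n/2}$.
\end{proof}

\subsection{Iterated monodromy groups}
The map studied in~\cite{Nek} is
\[f(z,w)=\bigl((1-2z/w)^2,\ (1-2/w)^2\bigr).\]
Its post-critical set consists of six lines, while a map in Theorem~\ref{th:plane}\,(1) has five. On the post-critical line $w=1$ it acts as the polynomial $(1-2z)^2$. Hence $f$ and all its iterates are rigid.

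The model in~\cite{Nek} is built from the iterated monodromy group, which depends only on the partial self-covering $f:U_1\to U$. One cannot replace Definition~\ref{def:equiv} by an isomorphism of these groups. Consider
\[f_\pm(z,w)=(z^2+i,\ w^2\pm i).\]
The homeomorphism $(z,w)\mapsto(z,\overline w)$ conjugates $f_+$ to $f_-$ on $\C^2\supset U$. So their iterated monodromy groups coincide as self-similar groups.

A projective conjugacy would preserve the line at infinity and the two families of parallel post-critical lines. It would therefore act on the two coordinates separately, possibly exchanging them. Since $z^2+i$ and $z^2-i$ are not affinely conjugate, $f_-$ is projectively conjugate neither to $f_+$ nor to its complex conjugate. Both maps are rigid, so they are not topologically conjugate on $\PP^2$, although they are on $\C^2$.

\end{document}
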